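\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\on}{\operatorname}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\End}{\on{End}}
\newcommand{\Ad}{\on{Ad}}
\newcommand{\tr}{\on{tr}}
\newcommand{\Sk}{\on{Sk}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}

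\begin{document}

\title[The torus skein algebra and the quantum unitary dual]{The skein algebra of the torus and the unitary dual of a complex quantum group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simply connected simple complex group with compact form $K$, and let $q>0$, $q\neq 1$. We prove that the $G$-skein algebra of the torus is the algebra of Weyl group invariants in a quantum torus. The same holds for generic $q$. We also prove that the irreducible unitary representations of the complex quantum group $G_q$ correspond to pairs $(s,E)$, where $s\in K$ is taken up to conjugacy and $E$ is an irreducible unitary representation of $Z_G(s)$ with real infinitesimal character. Both results were known in type $A$. We deduce them from a description of the annular category of $U_q(\g)$ near an arbitrary central character, which is obtained by letting one leg of a Knizhnik-Zamolodchikov associator take values in an enveloping algebra.
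\end{abstract}

\maketitle

\section{Introduction}

In \cite{FG}, Frohman and Gelca identified the Kauffman bracket skein algebra of the torus with the $\ZZ/2$-invariants of a quantum torus. For any simply connected simple group $G$ there is a quantum torus $\DD_q$ with an action of the Weyl group $W$, and $\DD_q^W$ is expected to be the $G$-skein algebra of the torus (see \cite{Si,BBJ}). This is the $q$-analogue of the theorem of Wallach and Levasseur-Stafford on radial parts of invariant differential operators \cite{Wa,LS1,LS2}. It was proved for $GL_N$ and $SL_N$ by Gunningham, Jordan and Vazirani \cite{GJV}, using Schur-Weyl duality.

In \cite{PW}, Podle\'s and Woronowicz defined the quantum Lorentz group as the Drinfeld double of $SU_q(2)$. Its unitary dual was found by Pusz \cite{Pu}. The same construction gives a quantum group $G_q$ for every $G$ (see \cite{VY}). Arano \cite{Ar} showed that unitarity for $G_q$ agrees with unitarity for $G$ when the imaginary part of the parameter is small enough. This gives the whole unitary dual in type $A$, but leaves out part of the parameters in the other types.

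In this paper, we settle both questions for all $G$. We prove that the skein algebra of the torus is $\DD_q^W$ (Theorem \ref{thm:skein}), and we express the whole unitary dual of $G_q$ through the unitary duals of ordinary complex groups (Theorem \ref{thm:unitary}). To our knowledge, neither result was available outside type $A$.

Both questions concern the annular category $\cA$ of $U_q(\g)$: the first asks for its zeroth Hochschild homology, and the second for its $*$-representations. The category $\cA$ is linear over $\CC[T]^W$, where $T$ is a maximal torus. Write a point of $T$ as $sq^{2\la}$, with $s$ in the compact torus and $\la$ real. We show that the completion of $\cA$ at this point is the completion at $\la$ of a category of free Harish-Chandra bimodules for $L=Z_G(s)$ (Theorem \ref{thm:main}). This is an analogue of the reduction theorems of Lusztig and Barbasch-Moy for affine Hecke algebras \cite{Lu,BM}.

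The comparison functor comes from the idea of Enriquez and Etingof \cite{EE1}. If one leg of an associator is kept in $U(\g)$ and treated as a variable, then the pentagon becomes the dynamical twist equation, and for the Knizhnik-Zamolodchikov (KZ) associator the twist is holomorphic in an explicit region. That twist has poles, so it does not reach every central character. We therefore use one twist for each $s$. For $s$ of finite order, such twists appear in \cite{EE2,En}, and they were related to quantum groups in \cite{Br,DNTY}. The main new step is to prove that the resulting functor is full. For this we recover the coefficients of the KZ equation from its monodromy (Lemma \ref{lem:RH}).

\section{The annular category and its classical counterpart}

Let $\g=\on{Lie}G$. We fix a compact form $K$ and a maximal torus $T\subset G$ such that $T_c=T\cap K$ is a maximal torus of $K$. Let $\h=\on{Lie}T$, let $P$ be the weight lattice, and let $\h_\RR=\RR\otimes P$. We identify $\h$ with $\h^*$ by the invariant form for which short roots have square length $2$. Let $t\in S^2(\g)^\g$ be the inverse of this form, and $C$ the Casimir element. We fix $q>0$, $q\ne1$, and set
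$$
\hbar=\frac{\log q}{\pi i}\in i\RR .
$$
For $\xi\in\h$, define $q^\xi\in T$ by $e^\gamma(q^\xi)=q^{(\gamma,\xi)}$, $\gamma\in P$. Each element of $T$ is uniquely of the form $sq^{2\la}$ with $s\in T_c$, $\la\in\h_\RR$.

\subsection{The annular category}

Let $\cC$ be the Drinfeld category \cite{Dr}. Its objects are the finite dimensional $G$-modules, with the usual tensor product. The associativity constraint is the KZ associator $\Phi$ of the equation $Y'=\hbar(t^{1,2}/z+t^{2,3}/(z-1))Y$. The braiding is $\beta=\sigma q^t$, where $\sigma$ is the flip. We equip all objects with $K$-invariant scalar products. By \cite{KL,NT}, $\cC$ is unitarily equivalent, as a ribbon category, to the category of finite dimensional $U_q(\g)$-modules of type $1$.

\begin{definition}
{\it The {\rm annular category} $\cA$ is the linear category obtained from $\cC$ by adjoining isomorphisms $\tau_{X,Y}:X\otimes Y\to Y\otimes X$, natural in $X$ and $Y$, subject to
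\begin{equation}\label{trace}
\tau_{X\otimes Y,V}=\Phi\,\tau_{Y,V\otimes X}\,\Phi\,\tau_{X,Y\otimes V}\,\Phi .
\end{equation}
We set $\tau_V=\tau_{V,\mathbf 1}\in\cA(V,V)$.}
\end{definition}

This category is also called the tube category, or the horizontal trace of $\cC$ (see \cite{BPW}). We will use the following known facts.

\medskip
(A1) (See \cite{BBJ,GJS}.) $\cA$ is the skein category of the annulus, and $\tau_{X,Y}$ carries $X$ around the hole. Thus $\beta_{X,Y}^{-1}\tau_{X,Y}$ makes $X$ go once around the hole, passing between the hole and $Y$. Adding loops next to the hole makes $\cA$ linear over the representation ring $Z=\CC[T]^W$. Let $M_\la$ be the irreducible module with highest weight $\la-\rho$. Threading a strand colored $M_\la$ through the hole gives a functor $\cA\to\cC$, $V\mapsto M_\la\otimes V$, under which $z\in Z$ acts by $z(q^{2\la})$.

\medskip
(A2) $\cA(V,V')$ is a free $Z$-module of rank $\dim\Hom_T(V,V')$. Indeed, it equals $\Hom_{U_q(\g)}(V,\cO_q\otimes V')$, where $\cO_q$ is the locally finite part of the simply connected form of $U_q(\g)$, whose center is $Z$. So this is the separation of variables theorem (\cite{JL}, and \cite{VY} for numerical $q$).

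\medskip
(A3) (See \cite{NY,Ar,VY}.) The involution $*$ of $\cC$ extends to $\cA$ by $\tau^*=\tau^{-1}$. By an $\cA$-module we mean a linear functor from $\cA$ to finite dimensional vector spaces. It is called unitarizable if its spaces have scalar products making it a $*$-functor. Let $G_q$ be the Drinfeld double of the compact quantum group $K_q$. Then $\pi\mapsto(V\mapsto(\pi\otimes V)^{K_q})$ is a bijection between the classes of irreducible unitary representations of $G_q$ and of irreducible unitarizable $\cA$-modules.

\subsection{Free Harish-Chandra bimodules}\label{sect:classical}

Let $s\in T_c$, $L=Z_G(s)$, $\lf=\on{Lie}L$. Since $G$ is simply connected, Steinberg's theorem says that $L$ is connected, and that its Weyl group $W_L$ is the stabilizer of $s$ in $W$. Let $t_L$ and $C_L$ be the analogues of $t$ and $C$ for the restriction of the form to $\lf$. We identify the center $Z_L$ of $U(\lf)$ with $\CC[\h]^{W_L}$ by the Harish-Chandra isomorphism, and denote by $\m_\la$ the maximal ideal of a point $\la\in\h$.

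Let $\cH_L$ be the category with the same objects as $\cC$, and with
$$
\cH_L(V,V')=\big(U(\lf)\otimes\Hom(V,V')\big)^L .
$$
The factor $U(\lf)$ is given the number $0$, and we use the usual superscript notation. For example, $C_L^{01}-C_L^0=2t_L^{0,1}+C_L^1$. The following facts are classical \cite{Ko1,Ko2,BG}.

\medskip
(H1) $\cH_L(V,V')$ is a free $Z_L$-module of rank $\dim\Hom_T(V,V')$.

\medskip
(H2) The action on tensor products with a generic Verma module gives isomorphisms
$$
\cH_L(V,V')\otimes_{Z_L}\CC(\h)\simeq\bigoplus_\gamma\Hom(V[\gamma],V'[\gamma])\otimes\CC(\h),
$$
compatible with composition. They take an $L$-morphism to its restrictions to the weight spaces. On $V[\gamma]$, the element $C_L^{01}-C_L^0$ becomes the function $2(\xi,\gamma)+(\gamma,\gamma)$ of $\xi\in\h$.

\medskip
(H3) Let $M$ be an irreducible $L$-module with infinitesimal character $\xi$, far enough from the walls for a given $V$. Then $\cH_L(V,V)/\m_\xi\to\End_L(M\otimes V)$ is an isomorphism. Indeed, it is onto by Burnside's theorem, and the dimensions agree.

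\medskip
Let $(e_a)$ be an orthonormal basis of $\lf$. Define
\begin{equation}\label{def:P}
\mathsf P_V=\sum_a e_a\otimes(v\mapsto e_a\otimes v)\in\cH_L(V,\g\otimes V).
\end{equation}
The multiplication map $\CC\oplus(U(\lf)_{\le n-1}\otimes\lf)\to U(\lf)_{\le n}$ is onto and $L$-equivariant. By induction on $n$, the category $\cH_L$ is generated by the $\mathsf P_V$ and the $L$-morphisms.

\section{The dynamical twist attached to $s$}

\subsection{The twisted KZ equations}

For $0<\theta\le1$, let $\g_\theta$ be the subspace of $\g$ on which $\Ad s=e^{-2\pi i\theta}$. Write $t=\sum t_\theta$ with $t_\theta\in\g_\theta\otimes\g$, so that $t_1=t_L$. Set
$$
r(u)=\sum_{0<\theta\le1}t_\theta\,\frac{e^{\theta u}}{e^u-1}.
$$
Let $s^{(j)}$ denote the action of $s$ in the $j$th factor. The function $r$ is $L$-invariant, and
\begin{equation}\label{prop:r}
r^{1,2}(u)+r^{2,1}(-u)=t_L,\qquad s^{(1)}r(u+2\pi i)=r(u)s^{(1)} .
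\end{equation}
We have $r(u)=t/u+O(1)$ at $u=0$. As $\on{Re}u\to-\infty$ (resp., $+\infty$), $r(u)$ tends exponentially fast to $0$ (resp., to $t_L$). Consider the system
\begin{equation}\label{KZ}
\frac{\partial Y}{\partial u_j}=\hbar H_jY,\qquad H_j=t_L^{0,j}+\frac12C_L^j+\sum_{k\ne j}r^{j,k}(u_j-u_k),
\end{equation}
where $1\le j,k\le n$. Its coefficients are endomorphisms of $V_1\otimes\dots\otimes V_n$ in $\cH_L$.

\begin{lemma}
The system (\ref{KZ}) is flat.
\end{lemma}

{\em Proof.} By (\ref{prop:r}), $\partial H_j/\partial u_k=\partial H_k/\partial u_j$. If $n=2$, then $H_1+H_2=\frac12(C_L^{012}-C_L^0)$ commutes with all $L$-invariant elements, so $[H_1,H_2]=0$. For $n>2$, it remains to show that
\begin{equation}\label{three}
[r^{1,2},r^{2,3}]+[r^{1,3},r^{2,1}]+[r^{1,3},r^{2,3}]=0 .
\end{equation}
For $s=1$, this is the flatness of the usual KZ system in the variables $e^{u_j}$. Let $s$ have order $N$, and set $\zeta=e^{2\pi i/N}$, $w=e^{u/N}$. Then
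$$
r(u)=\frac1N\sum_{k\in\ZZ/N}(\Ad s^{-k}\otimes1)(t)\,\frac{w}{w-\zeta^k}.
$$
Take the identity for $s=1$ at the points $\zeta^{-k}w_1,\zeta^{-l}w_2,w_3$, apply $\Ad s^{-k}\otimes\Ad s^{-l}\otimes1$, and sum over $k,l$. This gives (\ref{three}). Finally, $r$ depends continuously on $s$ in the set of elements of $T_c$ with centralizer $L$, and the elements of finite order are dense in this set.
\hfill\qed\medskip

\subsection{The twist}

Fix $\la\in\h_\RR$ and $k\ge1$. We work in the category $\cH_L/\m_\la^k$, whose morphism spaces are finite dimensional. By (H2), $C_L^{0I}$ has real spectrum there, for any set $I$ of factors. Take $n=2$, $u_1=u$, $u_2=0$. We obtain the equation
\begin{equation}\label{ODE}
Y'(u)=(a+\hbar r^{1,2}(u))Y(u),\qquad a=\frac\hbar2(C_L^{01}-C_L^0).
\end{equation}
Its exponents at $-\infty$, $0$, $+\infty$ are
\begin{equation}\label{exponents}
a,\qquad \hbar t^{1,2},\qquad a+\hbar t_L^{1,2}=\frac\hbar2(C_L^{012}-C_L^{02}).
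\end{equation}
All three have purely imaginary spectrum. So there are unique solutions $Y_0,Y_1$ in the half-plane $\on{Re}u<0$ such that, for some $\delta>0$,
$$
Y_0(u)=(1+O(e^{\delta u}))e^{ua}\quad(u\to-\infty),\qquad Y_1(u)=(1+O(u))(-u)^{\hbar t^{1,2}}\quad(u\to0).
$$
Set
$$
\Psi=Y_1^{-1}Y_0,\qquad \mu=s^{(1)}e^{2\pi ia}=s^{(1)}q^{C_L^{01}-C_L^0}.
$$
For $s=1$, $\Psi$ is the KZ associator with its first leg in $U(\g)$. Up to the order of the factors, this is the twist of \cite{EE1} in its pentagon form, at a numerical value of $\hbar$. By (\ref{prop:r}),
\begin{equation}\label{period}
s^{(1)}Y_0(u+2\pi i)=Y_0(u)\mu .
\end{equation}

We also need the regularized holonomy along the segment from $0$ to $2\pi i$:
\begin{equation}\label{def:Omega}
\Omega=\lim_{\eps\to0+}\eps^{-\hbar t}\,s^{(1)}\,Y_1(2\pi i-i\eps)\,Y_1(i\eps)^{-1}\,\eps^{\hbar t}.
\end{equation}
We have $Y_1(\pm i\eps)\sim\eps^{\hbar t}q^{\mp t/2}$, and (\ref{period}) gives $s^{(1)}Y_1(u+2\pi i)=Y_1(u)\Psi\mu\Psi^{-1}$. Therefore
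\begin{equation}\label{Omega}
\Omega=q^{t/2}\,\Psi\mu\Psi^{-1}\,q^{t/2}.
\end{equation}

\begin{proposition}\label{prop:twist}
1. $\Psi$ satisfies the dynamical twist equation
$$
\Phi^{1,2,3}\Psi^{0,12,3}\Psi^{0,1,2}=\Psi^{0,1,23}\Psi^{01,2,3}.
$$

2. The morphisms $\sigma\Omega$ satisfy (\ref{trace}).
\end{proposition}

{\em Proof.} We use Drinfeld's method of asymptotic zones \cite{Dr}, in the following form. Let a flat connection be given in the interior of a polygon. Suppose that near each side, with normal coordinate $x$, it is the sum of $R\,dx/x$, of a connection along the side commuting with $R$, and of an error which is $O(x^\delta)$ in logarithmic coordinates. Suppose that each $R$ has imaginary spectrum. Then the product of the regularized holonomies along the sides is $1$. To see this, take the contour at distance $\eps$ from the boundary, whose holonomy is trivial. All propagators along it are bounded by powers of $|\log\eps|$, so the errors do not contribute as $\eps\to0$, and the factors $\eps^{\pm R}$ cancel.

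We apply this to (\ref{KZ}) with $n=3$ and $u_3=0$.

Proof of 1. Take the real region $u_1<u_2<0$, compactified to a pentagon. The limiting equations on the sides $u_1=-\infty$, $u_2=0$, $u_1=u_2$ are (\ref{ODE}) for the groups of factors $(01,2,3)$, $(0,1,23)$, $(0,12,3)$. On the side $u_1,u_2\to-\infty$, we get (\ref{ODE}) for $(0,1,2)$, in the variable $u_1-u_2$. On the side $u_1,u_2\to0$, we get the equation defining $\Phi$. Each residue is $\hbar$ times a real combination of commuting Casimir elements, so its spectrum is imaginary. This proves 1.

Proof of 2. Take the region $u_j=iy_j$, $0<y_2<y_1<2\pi$, and blow up the three corners to get a hexagon. When $y_j$ reaches $2\pi$, we apply $s^{(j)}$ and replace $y_j$ by $y_j-2\pi$, as (\ref{prop:r}) allows. We order the factors by decreasing $y_j$. Then the sides $y_1=y_2$, $y_2=0$, $y_1=2\pi$ give $\sigma\Omega$ for the pairs
$$
(V_1\otimes V_2,V_3),\qquad(V_1,V_2\otimes V_3),\qquad(V_2,V_3\otimes V_1).
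$$
Each of the other three sides gives $\Phi$. The resulting identity is (\ref{trace}).
\hfill\qed\medskip

\subsection{The comparison functor}\label{sect:functor}

By part 2 of the proposition, there is a functor $F':\cA\to\cH_L/\m_\la^k$ which is the identity on objects and on $G$-morphisms, and takes $\tau$ to $\sigma\Omega$. Let $F$ be the isomorphic functor $f\mapsto q^{C/4}F'(f)q^{-C/4}$. Since $2t=C^{12}-C^1-C^2$, formula (\ref{Omega}) gives
\begin{equation}\label{Ftau}
F(\tau_{X,Y})=\beta_{X,Y}\,\Psi\mu\Psi^{-1},\qquad F(\tau_V)=\mu .
\end{equation}
These functors are compatible for different $k$. Let $\wh Z_L$ be the completion of $Z_L$ at $\la$. On endomorphisms of $\mathbf 1$, the functor $F$ gives a homomorphism $\varphi:Z\to\wh Z_L$.

\begin{lemma}\label{lem:linear}
$F(zf)=\varphi(z)F(f)$ for every $z\in Z$ and every morphism $f$ of $\cA$.
\end{lemma}

{\em Proof.} Let $\cM$ be the category of $\lf$-modules killed by a finite product of ideals $\m_\xi$, $\xi\in\h_\RR$. It is stable under tensoring with objects of $\cC$ \cite{Ko2}. The twist equation says that $\Psi$ makes $\cM$ a module category over $\cC$.

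Up to a framing scalar, a loop with irreducible color $X$ acts on $V$ as the composition
$$
V\to X\otimes(X^*\otimes V)\xrightarrow{\ \beta^{-1}\tau\ }X\otimes(X^*\otimes V)\to V,
$$
where the outer maps are coevaluation and evaluation. Let $M\in\cM$. By (\ref{Ftau}), the middle map acts on $M\otimes X\otimes X^*\otimes V$ as the automorphism $\mu$ of $M\otimes X$, transported by associativity constraints. By coherence for module categories, the composition acts on $M\otimes V$ as the same composition for $V=\mathbf 1$, tensored with $\on{id}_V$. Now take $M=U(\lf)/\m_\la^kU(\lf)$.
\hfill\qed\medskip

Note that for $s=1$ and $\la-\rho$ dominant integral, $F$ followed by the action on $M_\la\otimes V$ is the functor described in (A1).

\section{The local structure of the annular category}

\subsection{}

\begin{theorem}\label{thm:main}
Let $y=sq^{2\la}$ with $s\in T_c$, $\la\in\h_\RR$. Let $L=Z_G(s)$, and let $\wh Z$ be the completion of $Z$ at $y$.

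1. We have $\varphi(z)(\xi)=z(sq^{2\xi})$, and $\varphi$ induces an isomorphism $\wh Z\to\wh Z_L$.

2. For all $V,V'$, the functor $F$ induces an isomorphism
$$
\cA(V,V')\otimes_Z\wh Z\to\cH_L(V,V')\otimes_{Z_L}\wh Z_L .
$$
\end{theorem}

The proof rests on the following lemma. It is a version of the classical fact that a subbundle of degree zero of a trivial bundle on $\mathbb P^1$ is constant.

\begin{lemma}\label{lem:RH}
Let $B$ be the endomorphism algebra of $V_1\otimes V_2$ in $\cH_L/\m_\la^k$. The unital subalgebra $B'\subset B$ generated by $\mu$ and $\Psi^{-1}q^{2t}\Psi$ contains $s^{(1)}$, $a$ and $\Psi$.
\end{lemma}

{\em Proof.} Let $B$ act on itself by left multiplication, and let $d=\dim B'$. Consider (\ref{ODE}) in the space $\wedge^dB$, where $a,t_\theta$ act as derivations and $s^{(1)},Y_0,\Psi$ act as group elements. The exponents (\ref{exponents}) still have imaginary spectrum, and $s^{(1)}$ is semisimple with eigenvalues of modulus $1$.

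Let $v$ span the line $\wedge^dB'$. It is an eigenvector of $\mu=s^{(1)}e^{2\pi ia}$. The two factors commute, and the second has positive spectrum. Hence $s^{(1)}$ and $a$ are polynomials in $\mu$. Thus $s^{(1)}v=cv$ and $av=\alpha v$, with $|c|=1$ and $\alpha\in i\RR$. In the same way, $\Psi v$ is an eigenvector of $q^{2t}=e^{2\pi i\hbar t}$, so $\hbar t\Psi v=\alpha'\Psi v$ with $\alpha'\in i\RR$. Set
$$
f(u)=e^{-\alpha u}(1-e^u)^{-\alpha'}Y_0(u)v,\qquad\on{Re}u<0 .
$$
By (\ref{period}), $s^{(1)}f(u+2\pi i)=cf(u)$. Since $Y_0v=Y_1\Psi v$, the function $f$ is holomorphic at $0$, and hence at all points of $2\pi i\ZZ$. The equation has no other singular points, so $f$ is entire.

In the strip $0\le\on{Im}u\le2\pi$, we have $f(u)\to v$ as $\on{Re}u\to-\infty$. As $\on{Re}u\to+\infty$, $f$ grows at most polynomially in $u$, because the third exponent has imaginary spectrum. The component of $f$ in an eigenspace of $s^{(1)}$ has a Fourier expansion $\sum_{n\in\ZZ}f_ne^{(\kappa+n)u}$ with $\kappa\in\RR$. The two growth estimates force $f_n=0$ unless $\kappa+n=0$. Therefore $f(u)=v$ for all $u$.

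So $Y_0(u)$ preserves the subspace $B'$. As $1\in B'$, we get $Y_0(u)\in B'$, and hence $a+\hbar r(u)=Y_0'Y_0^{-1}\in B'$. Taking the limit at $-\infty$ and the residue at $0$, we find that $a,t\in B'$. Then $s^{(1)}=\mu e^{-2\pi ia}$ and $\Psi=\lim_{u\to0-}(-u)^{-\hbar t}Y_0(u)$ also lie in $B'$.
\hfill\qed\medskip

\subsection{Proof of Theorem \ref{thm:main}}

{\em Step 1: the functor $F:\cA\to\cH_L/\m_\la^k$ is full.} Its image $\mathcal I$ contains all $G$-morphisms. In particular, it contains $\beta$, $q^{2t}$, and the ordinary flips, evaluations and coevaluations. By (\ref{Ftau}), it contains $\Psi\mu\Psi^{-1}$. So it contains $\Psi B'\Psi^{-1}$, which equals $B'$ by Lemma \ref{lem:RH}. Thus the endomorphisms $s^{(1)}$ and $t_L^{0,1}+\frac12C_L^1$ of $X\otimes Y$ lie in $\mathcal I$, for all $X,Y$.

Let $f\in\Hom_L(V,V')$. The conjugacy class of $s$ is closed and isomorphic to $G/L$. So the map $gsg^{-1}\mapsto gfg^{-1}$ extends to an equivariant regular map $G\to\Hom(V,V')$. By the Peter-Weyl theorem, this map has the form $g\mapsto\tr_X((g\otimes1)\tilde f)$, where $\tilde f\in\Hom_G(X\otimes V,X\otimes V')$. Setting $g=s$, we express $f$ as a composition of $G$-morphisms and $s^{(1)}$. So $\mathcal I$ contains all $L$-morphisms, and therefore it contains $t_L^{0,1}$.

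Finally, $\mathsf P_V$ is the composition of the coevaluation $V\to\g\otimes\g^*\otimes V$, of $t_L^{0,1}$, and of a $G$-equivariant left inverse $\g\otimes\g^*\to\g$ to $\on{ad}$. So $\mathcal I$ contains the generators of $\cH_L$ found in Section \ref{sect:classical}.

\medskip
{\em Step 2: $F$ is an isomorphism after completion at some point.} Let $x\in T/W$ be the point defined by $\varphi$ modulo $\m_\la$, and let $\wh Z_x$ be the completion of $Z$ at $x$. By Step 1, $\varphi$ induces a surjection $\wh Z_x\to\wh Z_L$. Both rings are power series rings in $\dim T$ variables, so it is an isomorphism. By Lemma \ref{lem:linear}, we get a linear map
$$
\cA(V,V')\otimes_Z\wh Z_x\to\cH_L(V,V')\otimes_{Z_L}\wh Z_L .
$$
It is onto by Step 1 and Nakayama's lemma. By (A2) and (H1), both sides are free of the same finite rank, so it is bijective.

\medskip
{\em Step 3: the characteristic identity.} Consider the polynomial
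$$
\chi_V(\eta)=\prod_\gamma\big(\eta-q^{(\gamma,\gamma)}e^\gamma\big)\in Z[\eta],
$$
where $\gamma$ runs over the distinct weights of $V$. We claim that $\chi_V(\tau_V)=0$ in $\cA(V,V)$.

Apply Step 2 with $s=1$ and $\la$ dominant integral, far from the walls. Then $x=q^{2\la}$ by (A1). By (H3), the fiber of $\cA(V,V)$ at $x$ is $\End_G(M_\la\otimes V)$. By (\ref{Ftau}), $\tau_V$ acts on the summands $M_{\la+\gamma}$ by $q^{2(\la,\gamma)+(\gamma,\gamma)}$. So $\chi_V(\tau_V)$ vanishes in this fiber. These points $x$ are Zariski dense and $\cA(V,V)$ is free, which proves the claim.

\medskip
{\em Step 4: computation of $\varphi$.} Return to arbitrary $s$ and $\la$. Let $\wh\cO$ be the completed local ring of $\h$ at $\la$. By (\ref{Ftau}) and (H2), the eigenvalues of $F(\tau_V)$ over the fraction field of $\wh\cO$ are the functions $q^{(\gamma,\gamma)}e^\gamma(sq^{2\xi})$. They are pairwise distinct, and by Step 3 they are roots of $\varphi(\chi_V)$. Their number is the degree of $\chi_V$, so they are all of its roots.

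Taking the sum of the roots, we get $\varphi(z)(\xi)=z(sq^{2\xi})$ for $z=\sum_\gamma q^{(\gamma,\gamma)}e^\gamma$. As $V$ runs over the irreducible modules, these elements form a basis of $Z$, by triangularity. So the formula holds for all $z$, and $x$ is the class of $y$. Together with Step 2, this proves the theorem.
\hfill\qed

\section{The skein algebra of the torus}

\subsection{}

Let $\Sk_q$ be the span of $\cC$-colored ribbon graphs in $S^1\times S^1\times[0,1]$, modulo the relations which hold in $\cC$, with the product given by stacking. Cutting along an annulus gives (see \cite{GJS})
$$
\Sk_q=HH_0(\cA):=\Big(\bigoplus_V\cA(V,V)\Big)\Big/\on{span}(fg-gf).
$$
The skein module of the solid torus is $HH_0(\cC)$, with basis $[M_\la]$. The class of $f\in\cA(V,V)$ acts on it by taking $[M_\la]$ to the class of the endomorphism $f$ of $M_\la\otimes V$. We order the product in $\Sk_q$ so that this is a left action.

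Let $\DD_q=\bigoplus_{\gamma\in P}\mathsf T_\gamma\,\CC[T]$ be the quantum torus with relations
$$
\mathsf T_\gamma\mathsf T_{\gamma'}=\mathsf T_{\gamma+\gamma'},\qquad e^{\nu}\,\mathsf T_\gamma=q^{2(\nu,\gamma)}\,\mathsf T_\gamma\,e^{\nu}.
$$
The group $W$ acts on it by permuting the $\mathsf T_\gamma$ and the $e^\nu$.

Since $\chi_V(\tau_V)=0$, the algebra $\cA(V,V)\otimes_Z\CC(T)$ contains the spectral projectors $p_\gamma$ of $\tau_V$ for the eigenvalues $q^{(\gamma,\gamma)}e^\gamma$. For $f\in\cA(V,V)$ and a weight $\gamma$ of $V$, set
\begin{equation}\label{def:c}
c_\gamma(f)=\frac{\on{Tr}(fp_\gamma)}{\dim V[\gamma]}\in\CC(T),
\end{equation}
where $\on{Tr}$ is the trace in the left regular representation. For the other $\gamma$, set $c_\gamma(f)=0$.

\begin{theorem}\label{thm:skein}
1. The map $f\mapsto\sum_\gamma\mathsf T_\gamma\,c_\gamma(f)$ is an isomorphism of algebras $\Sk_q\to\DD_q^W$.

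2. The same is true for the skein algebra of $U_q(\g)$ over $\QQ(q^{1/N})$, where $q$ is an indeterminate and $N$ is a positive integer with $N(P,P)\subset\ZZ$.
\end{theorem}

\subsection{The classical case}

For $f\in\cH_L(V,V)$, let $c^L_\gamma(f)\in\CC(\h)$ be the trace of $f$ on $V[\gamma]$ under (H2). It is also given by (\ref{def:c}), with the spectral projectors of $C_L^{01}-C_L^0$. By (H3), if $\xi$ is far from the walls and outside finitely many hyperplanes, then $c_\gamma^L(f)(\xi)$ is the trace of $f$ on the multiplicity space of the summand of $M\otimes V$ with infinitesimal character $\xi+\gamma$.

Let $D(L)$ be the algebra of differential operators on $L$, and let $J$ be the left ideal generated by the vector fields of the conjugation action. We use the following theorem.

\medskip
{\it The radial part map, conjugated by the Weyl denominator, is a surjection $D(L)^L\to D(T)^{W_L}$ with kernel $J^L$.}

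\medskip\noindent
It is proved in \cite{Wa,LS1,LS2} for the adjoint action on a reductive Lie algebra. The statement is \'etale local on $L/\!\!/L$, so it passes to connected reductive groups by Luna's slice theorem (see also \cite{Gi}).

\begin{proposition}\label{prop:classical}
The functions $c_\gamma^L(f)$ are polynomials, and they define an isomorphism $HH_0(\cH_L)\to\big(\bigoplus_{\gamma\in P}\CC[\h]\big)^{W_L}$.
\end{proposition}

{\em Proof.} Every $L$-module is a summand of a $G$-module. So we may allow all finite dimensional $L$-modules as objects without changing $HH_0$.

Identify $D(L)$ with the regular functions $L\to U(\lf)$, by letting $u\in U(\lf)$ take a matrix coefficient $g\mapsto\tr(mg)$ to $g\mapsto\tr(mug)$. To $f=\sum u\otimes b\in\cH_L(V,V)$, assign the operator $d_f=\sum\tr_V(bg)\,u$. By the Peter-Weyl theorem, this identifies $D(L)^L$ with the quotient of $\bigoplus_V\cH_L(V,V)$ by the commutators with $L$-morphisms. So we have a surjection $D(L)^L\to HH_0(\cH_L)$.

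The operator $d_f$ takes the character of $M$ to $g\mapsto\tr_{M\otimes V}(fg)$. By the Weyl character formula, its radial part is $\sum_\gamma e^\gamma c_\gamma^L(f)(\partial)$. In particular, the $c_\gamma^L(f)$ are polynomials. Since the $c_\gamma^L$ are traces, the radial part map factors through $HH_0(\cH_L)$. By the theorem above, it remains to show that $J^L$ maps to zero in $HH_0(\cH_L)$.

The vector field of $x\in\lf$, followed by $u$, is the operator $xu-u\Ad_g(x)$. Hence $J$ is spanned over $\CC[L]$ by the operators $\Ad_{g^{-1}}(x)u-ux$. By complete reducibility, every element of $J^L$ has the form
$$
\sum\tr_V(bg)\big(\Ad_{g^{-1}}(x)u-ux\big),\qquad\sum u\otimes x\otimes b\in\big(U(\lf)\otimes\lf\otimes\End V\big)^L .
$$
Set $\mathsf Q=\sum u\otimes((x,\cdot)\otimes b)\in\cH_L(\g\otimes V,V)$. By (\ref{def:P}), the displayed operator is $d_{\mathsf P_V\mathsf Q}-d_{\mathsf Q\mathsf P_V}$. Its image in $HH_0(\cH_L)$ is zero.
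\hfill\qed\medskip

\subsection{Proof of Theorem \ref{thm:skein}}

Proof of 1. Let $y=sq^{2\la}$ be any point of $T$. Its stabilizer $W_y$ in $W$ is the stabilizer of $\la$ in $W_L$. The map $\xi\mapsto sq^{2\xi}$ identifies the completed local ring of $T$ at $y$ with $\wh\cO$, and is $W_y$-equivariant. By Theorem \ref{thm:main} and (H2), $F$ takes $p_\gamma$ to the projector onto $V[\gamma]$. Therefore
\begin{equation}\label{compare}
c_\gamma(f)=c_\gamma^L(F(f))\in\wh\cO .
\end{equation}
So $c_\gamma$ vanishes on commutators, and $c_\gamma(f)$ is regular at every point of $T$. Also $w(p_\gamma)=p_{w\gamma}$ for $w\in W$, so $w(c_\gamma(f))=c_{w\gamma}(f)$. Thus we have a $Z$-linear map $c:\Sk_q\to\DD_q^W$, where $Z$ acts on $\DD_q^W$ on the right.

Let us tensor $c$ with $\wh Z$. By Theorem \ref{thm:main}, the source becomes $HH_0(\cH_L)\otimes_{Z_L}\wh Z_L$. The target becomes
$$
\Big(\bigoplus_\gamma\CC[T]\Big)^W\otimes_Z\wh Z=\Big(\bigoplus_\gamma\wh\cO\Big)^{W_y}=\Big(\bigoplus_\gamma\CC[\h]\Big)^{W_L}\otimes_{Z_L}\wh Z_L .
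$$
By (\ref{compare}) and Proposition \ref{prop:classical}, $c\otimes\wh Z$ is bijective. The ring $\wh Z$ is faithfully flat over the localization of $Z$ at $y$, and $y$ is arbitrary. So $c$ is bijective.

It remains to check that $c$ is multiplicative. Let $\la$ be dominant integral, far from the walls and outside finitely many hyperplanes. The description of the fiber at $q^{2\la}$ in Step 3 shows that
$$
f\cdot[M_\la]=\sum_\gamma c_\gamma(f)(q^{2\la})\,[M_{\la+\gamma}].
$$
This agrees with the action of $c(f)$ in the representation of $\DD_q$ given by $\mathsf T_\gamma[\la]=[\la+\gamma]$, $e^\nu[\la]=q^{2(\nu,\la)}[\la]$. An element of $\DD_q$ is determined by its action on such vectors $[\la]$, because the points $q^{2\la}$ are Zariski dense. So $c$ is an algebra homomorphism.

Proof of 2. The category of $U_q(\g)$-modules, its annular category, and the map (\ref{def:c}) are defined over $\QQ(q^{1/N})$ and commute with extension of the field. Embed this field in $\CC$ by sending $q^{1/N}$ to a positive transcendental number, and apply 1.
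\hfill\qed

\section{The unitary dual of $G_q$}

\subsection{}

We regard $L$ as a real Lie group. A Harish-Chandra module $E$ for $L$ carries two commuting actions $x\mapsto x'$, $x\mapsto x''$ of $\lf$, whose sum integrates to an algebraic action of $L$ with finite multiplicities. A sesquilinear pairing between two such modules is invariant if $(x')^*=(x^*)''$ and $(x'')^*=(x^*)'$. Here $*$ is the antilinear map of $\lf$ equal to $-1$ on $\on{Lie}(L\cap K)$. By Harish-Chandra's theorem, the irreducible unitary representations of $L$ correspond to the irreducible modules with a positive invariant form.

We say that an irreducible $E$ is {\it real} if the infinitesimal character of the first action lies in $\h_\RR$. The same then holds for the second action \cite{Ko2}, so the Hermitian dual $E^h$ is real too.

The category $\cH_L$ acts on the spaces $(E\otimes V)^L$ through the first action. The free modules $U(\lf)\otimes V^*$ are projective generators \cite{BG}. So this gives a bijection between the irreducible modules $E$ with first infinitesimal character $\la$ and the irreducible modules over $\cH_L/\m_\la$. If $E$ is real, we compose with the functor $F'$ of Section \ref{sect:functor}, and obtain an $\cA$-module
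$$
\pi(s,E):V\mapsto(E\otimes V)^L .
$$

\begin{theorem}\label{thm:unitary}
Let $s$ run over a set of representatives of $T_c/W$, and $E$ over the classes of real irreducible Harish-Chandra modules for $Z_G(s)$.

1. The map $(s,E)\mapsto\pi(s,E)$ is a bijection onto the set of classes of irreducible $\cA$-modules.

2. $\pi(s,E)$ is unitarizable if and only if $E$ is.

Hence the unitary dual of $G_q$ is in bijection with the disjoint union, over $s\in T_c/W$, of the sets of real irreducible unitary representations of $Z_G(s)$.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:unitary}}

Proof of 1. By Schur's lemma, $Z$ acts on an irreducible $\cA$-module through a point of $T/W$. This point is the class of $sq^{2\la}$ for a unique representative $s$, and $\la\in\h_\RR$ is unique up to $W_L$. By Theorem \ref{thm:main}, $F'$ identifies the fiber of $\cA$ at this point with $\cH_L/\m_\la$. This proves 1.

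Proof of 2. We first show that an invariant pairing between real modules $E_1,E_2$ induces an $\cA$-invariant pairing between $\pi(s,E_1)$ and $\pi(s,E_2)$. Invariance under $G$-morphisms is clear, so we must show that $\Omega$ preserves the pairing.

On the line $u=iy$, equation (\ref{ODE}) reads
$$
\frac{dY}{dy}=i\hbar\big(p+\tilde r(y)\big)Y,\qquad p=t_L^{0,1}+\frac12\big(C_L^1+t_L^{1,2}\big),
$$
where
$$
\tilde r(y)=\frac{1}{2i\sin(y/2)}\Big(\cos(y/2)\,t_L+\sum_{0<\theta<1}e^{i(\theta-1/2)y}\,t_\theta\Big).
$$
Since $t_\theta^*=t_{1-\theta}$ for $0<\theta<1$, the operator $\tilde r(y)$ is skew-adjoint. Choose the basis of $\lf$ so that $e_a^*=e_a$. On $(E_j\otimes V_1\otimes V_2)^L$ we have $e_a''=-e_a'-e_a^{(1)}-e_a^{(2)}$. Therefore
$$
(t_L^{0,1})^*=\sum_ae_a^{(1)}e_a''=-t_L^{0,1}-C_L^1-t_L^{1,2},
$$
that is, $p^*=-p$. The number $i\hbar$ is real, so the propagator of the equation preserves the pairing. So do $s^{(1)}$ and $\eps^{\hbar t}$. By (\ref{def:Omega}), $\Omega$ preserves it as well.

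In particular, if $E$ is unitarizable, then so is $\pi(s,E)$.

Conversely, suppose that $\pi(s,E)$ is unitarizable. By the above, $\pi(s,E^h)$ is the Hermitian dual of $\pi(s,E)$, and hence is isomorphic to it. By 1, $E^h\simeq E$. So $E$ has a nondegenerate invariant Hermitian form, which induces such a form on $\pi(s,E)$. Since $\pi(s,E)$ is irreducible, the induced form is a real multiple of the positive one. After a change of sign, it is positive on $(E\otimes V)^L$ for every $G$-module $V$. Every irreducible $L$-module occurs in some $V$, so the form is positive on every isotypic component of $E$. Thus $E$ is unitarizable.

The last statement of the theorem follows from 1, 2 and (A3).
\hfill\qed

\medskip\noindent
{\bf Remark 1.} By Frobenius reciprocity, the $K_q$-types of $\pi(s,E)$ have the same multiplicities as the $K$-types of $\on{Ind}_{L\cap K}^KE$. So the unitary dual of $G_q$, as a set with these multiplicities, does not depend on $q$. Outside type $A$, the group $L$ need not be a Levi subgroup. For instance, the unitary dual of quantum $G_2$ contains the real unitary duals of $SL_3(\CC)$ and $SO_4(\CC)$.

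\medskip\noindent
{\bf Remark 2.} The theorem reduces the quantum classification to the classical one, and gives an explicit list whenever the latter is known. This is so, for example, for $G=Sp_{2n}$ by \cite{Ba}, and for $G=G_2$ by \cite{Du}.

\end{document}
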